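\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\par\noindent{\sf Proof.} }{\hspace*{\fill}$\Box$\vspace{1ex}}
\newcommand{\E}{{\bf E}}
\newcommand{\dv}{\mathop{\rm div}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{A Tight Lower Bound on the Average-Case Complexity of Generalized Shellsort}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Allow each pass of Shellsort to insertion-sort an arbitrary fixed family of
disjoint sublists. For every fixed number $p$ of passes, the least average
running time of such an algorithm is $\Theta(n^{1+\alpha_p})$. Here
$\alpha_p=1,\frac23,\frac12,\frac7{18},\frac{14}{43},\ldots$ is an explicit
rational with $2/(p+\frac43)<\alpha_p\le 2/(p+1)$. In particular, ordinary
$p$-pass Shellsort needs $\Omega(n^{1+\alpha_p})$ inversions on average for
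every increment sequence.

Additional Key Words and Phrases: Sorting, Shellsort, oblivious algorithms,
average-case complexity, integration by parts.
\end{abstract}

\section{Introduction}
How fast can Shellsort \cite{Sh59} be on average when it has only $p$ passes?
Jiang, Li and Vit\'anyi \cite{JLV00} proved the lower bound
$\Omega(pn^{1+1/p})$. Their argument does not use the fact that the sublists
are arithmetic progressions. We find the true order of magnitude in this
generality for every fixed $p$.

A {\em $p$-pass scheme} on $n$ keys prescribes, for each pass, a partition of
the $n$ positions into ordered lists, called {\em chains}. The pass
insertion-sorts every chain. The chains do not depend on the input, and the
final position of a key must depend only on its rank. The {\em cost} is the
number of inversions (swaps). The number of comparisons is at least the cost
and exceeds it by at most $pn$. Shellsort is the case in which the chains of
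pass $j$ are the residue classes modulo an increment $h_j$. Sorting networks
of depth $p$ with comparators of any arity are also schemes.

For two-pass Shellsort, Knuth \cite{Kn73} found the optimal average
$\Theta(n^{5/3})$. For three passes, Janson and Knuth \cite{JK97} built on
Yao \cite{Yao80} to obtain $O(n^{23/15})$, and conjectured that $O(n^{3/2})$
is attainable. Vit\'anyi \cite{Vi18} stated a lower bound in terms of the
increments. Its minimum over all sequences is again $pn^{1+1/p}$, and we do
not use it. Recently Du and Wan \cite{DW26} reached average time $O(n\log n)$
with $O(\log n)$ passes.\footnote{All logarithms are binary.} Pang
\cite{Pa26}, who reports an independent proof of this, gave the upper bound
$O(pn(n^3\log n)^{1/(p+3/2)})$ for all $p$ and compared it with the lower
bound of \cite{JLV00}. For Shellsort in the worst case see \cite{Pr72,PPS92}.
For the worst-case arity of sorting networks of constant depth see
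\cite{DKP22}.

\bigskip
\noindent{\bf Results:}
Theorem~\ref{sets} shows, for fixed $p$ and every scheme, that all but a
fraction $2^{-b}$ of the inputs cost $\Omega(n(n/b)^{\alpha_p})$. The average
bound $\Omega(n^{1+\alpha_p})$ follows in Theorem~\ref{average}.
Theorem~\ref{upper} constructs a scheme that matches it up to a constant
factor. This scheme is not ordinary Shellsort. Our lower bounds concern fixed
$p$, and for $b$ close to $n$ the bound of \cite{JLV00} remains the stronger
one.

In place of an encoding we use small deformations of the input.
Deformations that depend on the configuration are familiar from arguments of
Mermin--Wagner type, notably those of Richthammer \cite{Ri07} and of
Mi\l o\'s and Peled \cite{MP15}. We also use the standard projection of
isotonic regression. The construction owes its outline to columnsort
\cite{Le85}, to the butterfly tournament of Leighton and Plaxton \cite{LP98},
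and to Goodrich's randomized Shellsort \cite{Go11}.

\section{The Lower Bound}
Think of the keys as random real numbers. We can raise the value at a given
position by raising all keys that might come to occupy it. If these keys are
few, a long push hardly changes the distribution of the input, yet it changes
the rank of that value. So the position does not yet determine the rank. A
pass that mixes $M$ candidates multiplies the number of keys to be pushed by
$M$, but divides the affordable distance only by $\sqrt M$. This explains the
factor $2$ in the exponent. The main difficulty is that a chain might hold
keys that lie unexpectedly close together. We show that such keys move
together, so the scheme gains nothing from them.

\head{The exponent.}
For real $N$ and $\lambda>0$ put $\rho_0=a_0=N$. For $j\ge1$ let
\[
a_j=\rho_{j-1}-\lambda,\qquad S_{j,i}=\sum_{l=0}^{i-1}2^{i-1-l}a_{j-l},
\]
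\[
\rho_j=\min\left\{\frac{N+S_{j,j}}{2^j},\
 \min_{2\le i\le j}\frac{S_{j,i}}{2^i-2}\right\}.
\]
For $\lambda=1$, the number $a_p$ is a continuous piecewise linear function
of $N$ with slopes at least $1$. Let $N_p$ be its zero, and define
\[ \alpha_p=1/N_p . \]
The first values of $N_p$ are $1,\frac32,2,\frac{18}7,\frac{43}{14}$. From
now on $N=N_p\lambda$. Then $a_p=0$, and each $a_j$ and $\rho_j$ is a fixed
multiple of $\lambda$.

For $\Delta\ge0$ and $j<p$ define
\[
x_0(\Delta)=\Delta,\quad
x_j=\min\{x_{j-1},(x_{j-1}+a_j)/2\},\quad
y_j(\Delta)=2x_j(\Delta)-\Delta .
\]
Thus $y_j\le x_j$. If $\xi=x_{j-1}(\Delta)\ge a_j$, then
\begin{equation}\label{step}
x_j(\Delta)=\xi-(\xi-a_j)/2,\qquad y_j(\Delta)=y_{j-1}(\Delta)-(\xi-a_j).
\end{equation}
Let $G_j$ be the inverse function of $x_j$, and let $\Delta_j=G_j(\rho_j)$.

\begin{claim}\label{sched}
We have $p+1\le 2N_p<p+\frac43$. For $1\le j<p$:

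{\rm(a)} $a_j+\lambda/3<\rho_j\le a_j+\lambda/2\le a_{j-1}$.

{\rm(b)} $\Delta_j=\min\{N,2\rho_j\}$, and $y_j(\Delta_j-\Gamma)\ge\Gamma/2$
whenever $\Gamma/\lambda\ge0$ is small enough.

{\rm(c)} If $\Delta\ge a_{j-1}$, then $x_{j-1}(\Delta)\ge a_{j-1}$. If
$\Delta<a_{j-1}$, then $x_j(\Delta)\le x_j(a_{j-1})$ and
$y_j(\Delta)\le y_j(a_{j-1})$.
\end{claim}
\begin{proof}
Take $\lambda=1$. Apply $S_{j,i+1}=2^ia_j+S_{j-1,i}$ to the term that attains
$\rho_{j-1}$. This gives $\rho_j\le a_j+\frac12$, that is,
$a_{j+1}\le a_j-\frac12$. Hence $2N_p\ge p+1$, and $2a_j\ge q$ where $q=p-j$.

The first term in the definition of $\rho_j$ is at least $a_j+\frac12$. Since
$a_{j-l}\ge a_j+l/2$, the other terms satisfy
\[
\frac{S_{j,i}}{2^i-2}\ \ge\ a_j+\frac12-\frac{i-1-q}{2(2^i-2)}
\ \ge\ a_j+\frac12-\frac{2^{-q}}6 .
\]
This proves (a). Summing over $j$ gives $N_p<(p+1)/2+1/6$.

By induction $G_j(x)=\max_{0\le i\le j}(2^ix-S_{j,i})$ and
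$x_j(N)=(N+S_{j,j})/2^j$. The definition of $\rho_j$ therefore says that
$G_j(\rho_j)$ is at most $N$ and at most $2\rho_j$, with equality in one of
the two. If $y_j(\Delta_j)>0$, the rest of (b) follows by continuity.
Otherwise $G_j(\rho_j)=2\rho_j$, and only indices $i\ge2$ attain the maximum.
Then $x_j$ has slope at most $\frac14$ near $\Delta_j$, which suffices.

Finally, for $\Delta\le a_{j-1}$ we have $x_{j-1}(\Delta)=\Delta$ and
$y_j(\Delta)=\min\{\Delta,a_j\}$. This gives (c).
\end{proof}

\begin{theorem}\label{sets}
For every $p$ there is a $c>0$ with the following property. For every
$p$-pass scheme on $n$ keys and every $1\le b\le cn$, each set of at least
$n!/2^b$ input permutations contains one whose cost is at least
$c\,n(n/b)^{\alpha_p}$.
\end{theorem}

\noindent{\sf Proof.}
We first reduce the theorem to the following statement.
\begin{quote}
$(*)$ There is an $\epsilon>0$ such that every $p$-pass scheme on
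$n\ge1/\epsilon$ keys has cost at least $\epsilon n^{1+\alpha_p}$ with
probability at least $\epsilon$.
\end{quote}
Split the ranks into intervals, called groups, and condition on the initial
positions of each group. The positions of a group after every pass are then
determined. Within a chain, the keys of the group go from fixed places to
fixed places and arrive sorted. After renaming positions, each group
therefore passes through a $p$-pass scheme of its own. We call this scheme a
{\em restriction}. The costs of the restrictions add up to at most the whole
cost, and their inputs are independent and uniform.

Take $m=\lceil8b/\epsilon\rceil$ groups of nearly equal size. By $(*)$ and
Chernoff's bound, at least $\epsilon m/2$ groups each cost at least
$\epsilon\lfloor n/m\rfloor^{1+\alpha_p}$, except with probability at most
$e^{-b}<2^{-b}$. The theorem follows.

\head{Setting.}
Suppose $(*)$ fails. Then there is a sequence of schemes, with $n\to\infty$,
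whose cost is $o(n^{1+\alpha_p})$ with probability $1-o(1)$. All asymptotic
notation refers to this sequence, and $C$ denotes an absolute constant. Choose
integers $L=2^\lambda$ so that
\[ \omega=\log n-N\to\infty \]
so slowly that $\omega\le\log\lambda$ and the cost is still $o(nL)$ with
probability $1-o(1)$.

Let the key values $Z=(Z_1,\ldots,Z_n)$ be uniform in $[0,n]^n$, and let $f$
be an independent uniformly chosen key. We write {\em whp} for probability
$1-o(1)$ over $(Z,f)$. Call $f$ {\em short} if it moves at most $L$ places
along its chain in each pass. By the cost bound, $f$ is short whp.

A {\em wire of level $j$} is a position after pass $j$. Write $o(w)$ for the
key on wire $w$ and $\pi_w$ for its value. The function $\pi_w$ is Lipschitz
in $Z$, and almost everywhere it equals $Z_{o(w)}$ locally. Derivatives are
always taken almost everywhere. We use freely that two Lipschitz functions
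have the same gradient almost everywhere on the set where they agree.

Cut each chain of pass $j$ into {\em blocks} of $L$ consecutive places; the
last block may be smaller. The {\em outputs} of a block are its wires of
level $j$. Its {\em inputs} are the wires of level $j-1$ in this block and
the two adjacent blocks. A wire is an input of at most three blocks. A short
key enters on an input of the block in which it ends. Define
\[
\mu_j(x)=\log\#\{\mbox{outputs $u$ of the block in which $f$ ends pass $j$}:
|\pi_u-Z_f|\le2^x\}.
\]
This is a nondecreasing function with values in $[0,\lambda]$.

\head{Probes.}
A Lipschitz function $F$ has {\em weights} $k=(k_g(Z))_g$, with $k_g\ge0$, if
$(\nabla F\cdot\zeta)^2\le\sum_gk_g\zeta_g^2$ for all $\zeta$. Put
$|k|=\sum_gk_g$. The function $\pi_w$ has weights with $|k|=1$. The maximum,
or the Euclidean norm, of several functions has the sum of their weights. A
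product of at most three functions with values in $[0,1]$ has three times
that sum.

A {\em field} is a Lipschitz map $U:[0,n]^n\to[0,1]^n$ such that $U_g=0$
whenever $Z_g\in\{0,n\}$. It has weights $k$ if each coordinate does.

\begin{claim}\label{div}
If $U$ is a field with weights $k$ and $T$ is Lipschitz, then
\[
\E[U\cdot\nabla T]=-\E[T\dv U],\qquad
\E(\dv U)^2\le\E\sum_{g:\,U_g\ne0}k_g .
\]
\end{claim}
\begin{proof}
The identity is integration by parts. Extend $U$ periodically by reflection,
with $U_g$ odd in $Z_g$ and even in the other variables. Parseval's identity
gives $\E(\dv U)^2=\E\sum_{g,h}\partial_hU_g\,\partial_gU_h$. Only indices
with $U_g,U_h\ne0$ and $k_g,k_h>0$ contribute. For these,
\[
2\,\partial_hU_g\,\partial_gU_h\le
k_g(\partial_hU_g)^2/k_h+k_h(\partial_gU_h)^2/k_g .
\]
The definition of weights gives $\sum_h(\partial_hU_g)^2/k_h\le1$. Sum over
$g$ and $h$.
\end{proof}

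A {\em probe} of level $j$ consists of a field $V^w$, with weights $k^w$, for
each wire $w$ of that level. It has {\em type} $(x,y)$ if
\[
\frac1n\sum_w\E|k^w|\le4^{-x},\qquad
\frac1n\sum_w\E\sum_g\left|\partial_g\big((V^w_g)^2\big)\right|\le2^{-y}.
\]
It then also has every smaller type. It {\em carries} $f$ if $V^w_f=1$ for
the wire $w$ that holds $f$. Informally, $2^x$ is the affordable distance and
$2^{-y}$ is the density of the keys being pushed.

The {\em initial probe}, of level $0$, has
$V^w_w=\min\{1,\,2^{-N-\omega/2}\min\{Z_w,n-Z_w\}\}$, and all its other
coordinates are zero. It has type $(N+\omega/2,N+\omega/2)$ and carries $f$
whp.

\begin{claim}\label{transfer}
Given a probe of level $j-1$ and type $(x,y)$, and numbers $0\le s\le m$,
there is a probe of level $j$ and type
\[ \big(x-(m-s)/2-C,\ \min\{x,y\}-(m-s)-C\big) \]
with the following properties. Let $\mathcal B$ be the event that $f$ is
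short, $\mu_j(x)\le m$, and $f$ is carried by the old probe but not by the
new one.

{\rm(a)} If $s=0$, then $\mathcal B$ is empty.

{\rm(b)} For all $z\le x$ and all $m'$,
$\Pr[\mathcal B,\ \mu_j(z)\ge m']\le C(2^{s-m'}+2^{m-m'+z-x})$.
\end{claim}
\begin{proof}
Put $M=2^m$, $J=2^s$, $\ell=2^x/6$, and $\phi(t)=\min\{1,(2-|t|)_+\}$. A
{\em cell} is a block together with a point $t\in\ell\mathbb Z$. For a cell,
and for $v$ ranging over the inputs of its block, set
\[
X^v_g=V^v_g\,\phi\Big(\frac{\pi_v-t}\ell\Big),\qquad
W_g=\Big(\frac1J\sum_v(X^v_g)^2\Big)^{1/2}.
\]
Let $\delta$ be the $(\lfloor M\rfloor+1)$st smallest of the numbers
$|\pi_u-t|$ over the outputs $u$, or $\infty$ if there are fewer. Put
$\chi=\min\{1,(\delta/\ell-4)_+\}$. If $\chi>0$, at most $M$ outputs lie
within $4\ell$ of $t$. If at most $M$ outputs lie within $5\ell$ of $t$, then
$\chi=1$. For an output $u$ define the new field by
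\[
\tilde V^u_g=\max_t\ \chi\,\phi\Big(\frac{\pi_u-t}\ell\Big)\min\{1,W_g\}.
\]

Each cutoff $\chi$ or $\phi((\pi_w-t)/\ell)$ depends locally on one key. It
has total weight at most $\ell^{-2}$, and its gradient has $1$-norm at most
$1/\ell$. A wire $v$ has $X^v\ne0$ in at most $12$ cells. Hence the weights
$k^W$ of $W$ satisfy
\begin{equation}\label{cells}
\sum_{\rm cells}\E|k^W|\le\frac CJ\,n4^{-x},\qquad
\sum_{\rm cells}\E\sum_g|\partial_g(W_g^2)|\le\frac CJ\,n(2^{-y}+2^{-x}).
\end{equation}
Each cell contributes to at most $M$ outputs, and each output uses at most
four cells. This gives the stated type.

On $\mathcal B$, take the cell whose block is that of $f$ and whose point $t$
is nearest to $Z_f$. There $\chi=1$, and $X^v_f=1$ on the input $v$ that
holds $f$. As the new probe does not carry $f$, we have $W_f<1$. This is
impossible if $J=1$, which proves (a).

For (b) put $\ell_0=2^z$. We may assume $\ell_0\le\ell$, since otherwise the
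event is empty or the bound is trivial. For each cell and input $v$ consider
the field
\[ P^v_g=\chi\,(2X^v_g-1)_+\,\phi(W_g). \]
It pushes keys that are shared by few inputs. Indeed, for each $g$, at most
$16J$ inputs of the cell have $P^v_g\ne0$. Thus each weight $k^W_g$ is
counted at most $16J$ times when we apply Claim~\ref{div} to all the $P^v$.
By (\ref{cells}),
\[ \sum_{\rm cells}\sum_v\E(\dv P^v)^2\le Cn4^{-x}. \]

Let $\Phi$ be the odd function that equals the identity on $[0,\ell_0]$,
falls linearly to $0$ at $2\ell$, and vanishes afterwards. Put
$T^v=\sum_u\Phi(\pi_v-\pi_u)$, summed over the outputs. Where $P^v\ne0$, at
most $M$ outputs contribute. There $|T^v|\le M\ell_0$, and
\[
P^v\cdot\nabla T^v\ \ge
\sum_{u:\,|\pi_u-\pi_v|\le\ell_0}\big(P^v_{o(v)}-P^v_{o(u)}\big)-M\ell_0/\ell .
\]
Sum over all pairs of a cell and an input with $P^v\ne0$; there are at most
$12n$ of them. By Claim~\ref{div} and Cauchy--Schwarz, the left side has
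expectation at most $CnM\ell_0/\ell$. The terms $P^v_{o(u)}$ total at most
$CJn$, because an output is within $3\ell$ of at most seven points $t$.
Therefore
\[
\E\sum_{\rm cells}\sum_vP^v_{o(v)}\,\#\{u:|\pi_u-\pi_v|\le\ell_0\}
\le Cn(J+M\ell_0/\ell).
\]
Each key in the event of (b) has $P^v_f=1$ in the cell chosen above, so it
contributes at least $2^{m'}$. This proves (b).
\end{proof}

\head{Probes against ranks.}
For $\sigma\ge1$, let $\Psi$ rise linearly from $0$ to $1$ on
$[-\sigma,\sigma]$ and be constant on either side. Define the smoothed rank
and the local density of a wire by
\[
r_w=\sum_g\Psi(\pi_w-Z_g),\qquad
c_w=\frac1{2\sigma}\#\{g\ne o(w):|Z_g-\pi_w|<\sigma\}.
\]
Call the key on $w$ {\em typical} if $\frac12\le c_w\le2$. Its rank is then
within $5\sigma$ of $r_w$. If $\sigma\to\infty$ and $\sigma=o(n)$, the
density at $f$ tends to $1$ in mean, so $f$ is typical whp.

Every field $U$ satisfies $|U\cdot\nabla r_w|\le c_w$. Given a probe of type
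$(x,y)$, let $U^w$ be the coordinatewise square of $V^w$. It has weights
$4k^w$, and
\begin{equation}\label{flux}
U^w\cdot\nabla r_w=c_wU^w_{o(w)}-\beta_w,\qquad
\beta_w\ge0,\qquad \frac1n\sum_w\E\beta_w\le2^{-y}.
\end{equation}
Here $\beta_w=\sum_{g\ne o(w)}U^w_g\Psi'(\pi_w-Z_g)$. The last inequality
follows from $\E\sum_g\partial_g[U^w_g\Psi(\pi_w-Z_g)]=0$.

A {\em list} for a wire $w$ is a fixed set $A_w$ of ranks. Write $A_w^+$ for
its $5\sigma$-neighborhood in $\mathbb R$. A key is {\em listed} if its rank
is in the list of its wire. A level is {\em confined to size $R$} if it has
lists of size at most $R$ for which $f$ is listed whp.

\begin{claim}\label{lists}
Given a probe of type $(x,y)$ and lists of size at most $R$ at the same
level, the probability that $f$ is typical, carried and listed is at most
$C(\sigma R2^{-x}+2^{-y})$.
\end{claim}
\begin{proof}
The length $T_w$ of $A_w^+\cap(-\infty,r_w]$ is at most $10\sigma R$. By
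Claim~\ref{div}, the average of $\E[U^w\cdot\nabla T_w]$ over $w$ is at most
$20\sigma R2^{-x}$. Also $\nabla T_w={\bf1}[r_w\in A_w^+]\nabla r_w$. Now
apply (\ref{flux}).
\end{proof}

The next claim says that a wire which can be pushed far is rarely found in a
crowd of wires that stand still.

\begin{claim}\label{crowd}
Let level $j$ be confined to size $R$. Suppose a probe of level $j-1$ and
type $(x,y)$, with $y\to\infty$, carries $f$ whp. If $2^z\ge10\lambda^2R$ and
$K\to\infty$, then whp $\mu_j(z)<z-x+\lambda+\log K$.
\end{claim}
\begin{proof}
Put $\sigma=\lambda^2$, $\ell=2^z$, $J=KL2^{z-x}$ and $\tau=17\ell/J$. Since
$\sigma$ has order $\log^2n$, Chernoff's bound shows that, with probability
at least $1-n^{-2}$, every interval of length $2\sigma$ holds at most
$(1+o(1))2\sigma$ keys. We work on this event. The directional derivatives
below are $O(n)$, so its complement contributes $o(1)$ to their means.

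Fix a block. For each output $u$, let $q_u$ be $r_u$ minus the length of
$A_u^+\cap(-\infty,r_u]$. Then $|q_u-r_u|\le\ell$. Moreover $\nabla q_u=0$
unless $u$ is {\em astray}, by which we mean $r_u\notin A_u^+$. The expected
number of astray wires of level $j$ is $o(n)$.

Sort these points as $q_1\le q_2\le\cdots$. Let $\hat q$ be the Euclidean
projection of $q$ onto the convex set $\{\hat q_{i+1}-\hat q_i\ge\tau
\mbox{ for all }i\}$. Let $F$ be the union of the closed intervals of length
$\tau$ centered at the $\hat q_i$. The outputs that belong to one component
of $F$ form a {\em pile}.

The optimality conditions for the projection say that
$\sum_{i\le l}(\hat q_i-q_i)\le0$ for every $l$, with equality at the end of
each pile. So $q$ and $\hat q$ have the same mean on a pile, and the points
$q_u$ of a pile lie in the interior of its component.

We need one more fact: a point $r$ with at least $J$ of the $q_u$ within
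distance $4\ell$ is interior to $F$. If not, by symmetry we may suppose that
$l\ge J/2$ of the $q_u$ lie in $(r,r+4\ell]$. They are the first $l$ points
of the piles to the right of $r$, so their $\hat q_i$ have mean at most
$r+4\ell$. But the spacing forces this mean to be at least
$r+l\tau/2>r+4\ell$.

For an input $v$, let $T_v$ be the length of $F\cap(-\infty,r_v]$. It is
Lipschitz and at most $L\tau=17\cdot2^x/K$. If $r_v$ is interior to the
component of a pile $\Pi$, then
\[ \nabla T_v=\nabla r_v-\frac1{|\Pi|}\sum_{u\in\Pi}\nabla q_u, \]
and otherwise $\nabla T_v=0$. Let $\theta_\Pi$ be the fraction of $\Pi$ that
is astray. By (\ref{flux}),
\begin{equation}\label{pile}
U^v\cdot\nabla T_v\ge{\bf1}[r_v\mbox{ interior to }F]\,(1-\theta_\Pi)-e_v ,
\end{equation}
where $e_v=|c_v-1|+(1-U^v_{o(v)})+\beta_v+o(1)$. The average of $\E e_v$ over
$v$ is $o(1)$.

Call a short key {\em crowded} if it has $\mu_j(z)\ge\log J$. Consider such a
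key, its block, and the input $v$ that holds it. Smoothed rank is a
$2$-Lipschitz function of value, so at least $J$ of the $q_u$ are within
$3\ell$ of $r_v$. Hence $[r_v-\ell,r_v+\ell]$ is interior to $F$. In
particular, the output of the key belongs to the pile at $r_v$. The sum of
$\theta_\Pi$ over the crowded keys is therefore at most the number of astray
wires.

Now sum (\ref{pile}) over all blocks and inputs. Of the nonnegative terms
$1-\theta_\Pi$, keep only those of the crowded keys. By Claim~\ref{div}, the
left side has expectation at most $Cn/K$. So $f$ is crowded with probability
at most $C/K+o(1)$.
\end{proof}

\head{Rigidity.}
We next show that our hypothetical schemes must follow the schedule $\rho_j$
up to an error $o(\lambda)$. Here and in the proof, the error terms are
deterministic and do not depend on $Z$ or $f$.

\begin{claim}\label{rigid}
Whp, $\mu_j(\rho_{j-1}+o(\lambda))\ge\lambda-o(\lambda)$ for all
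$1\le j\le p$.
\end{claim}
\begin{proof}
Put $\kappa=\lceil\lambda^{1/3}\rceil$ and $d=\kappa^2$. Consider the probes
obtained from the initial one by applying Claim~\ref{transfer} with integers
$x,m,s$ of absolute value at most $2N$. There are $\lambda^{O(1)}$ of them.
We use only these probes, and round their types down to integers.

Discard the events in Claim~\ref{transfer}(b) with $z=x-d$, $m'$ an integer,
$s\le m'-\kappa$, and $m-m'\le d-\kappa$. Each has probability
$O(2^{-\kappa})$. Also discard the event that $f$ is carried at level $p$ with
type $(\kappa,\kappa)$. This has probability $o(1)$ by Claim~\ref{lists},
with $R=1$ and $\sigma=\lambda$, and a union bound. Finally, assume that $f$
is short and is carried by the initial probe. What remains holds whp.

Fix such a pair $(Z,f)$. If $f$ is carried at level $j-1$ with type $(x,y)$,
then it is carried at level $j$ with the following types:
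\begin{itemize}
\item[(I)] $(x-\mu_j(x)/2-O(1),\ \min\{x,y\}-\mu_j(x)-O(1))$;
\item[(II)] $(x-2d,\ \min\{x,y\}-2d)$, provided that
$\mu_j(x)-\mu_j(x-d)\le d-2\kappa$.
\end{itemize}
For (I) take $m=\lceil\mu_j(x)\rceil$ and $s=0$. For (II) take the same $m$,
with $m'=\lfloor\mu_j(x-d)\rfloor$ and $s=\max\{0,m'-\kappa\}$.

For $0\le j<p$ we construct an excess $E_j\in[0,N-\rho_j]$ such that $f$ is
carried at level $j$ with these types:
\begin{itemize}
\item[(i)] $(\rho_j+E_j-o(\lambda),\ y)$, where $y/d\to\infty$;
\item[(ii)] $(x_j(\Delta)-E_j/2-o(\lambda),\ y_j(\Delta)-E_j-o(\lambda))$,
for each $\Delta\in[0,\Delta_j]$.
\end{itemize}
The initial probe gives this with $E_0=0$.

Let $1\le j\le p$. Let $t=\rho_{j-1}+E_{j-1}-o(\lambda)$ be the first
coordinate in (i) at level $j-1$, and set
\[ D_j=E_{j-1}+\lambda-\mu_j(t),\qquad \gamma=1/(24N_p). \]
Then $E_{j-1}\le D_j\le2N$, so $\gamma D_j\le\lambda/12$. Scan the points
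$t,t-d,t-2d,\ldots$. Stop at the first point $t'$ where the proviso of (II)
holds or, if $j<p$, where $t'\le\rho_j+\gamma D_j$. Each step of the scan
lowers $\mu_j$ by more than $d-2\kappa$, so the scan has length $O(\lambda)$.
As $t-\mu_j(t)=a_j+D_j-o(\lambda)$, we obtain
\begin{equation}\label{scan}
\mu_j(x)\le\max\{x,t'\}-a_j-D_j+o(\lambda)\qquad(x\le t).
\end{equation}

Suppose $j<p$, and put $E_j=\max\{t'-\rho_j,\gamma D_j\}$. Take
$\Delta\le\Delta_{j-1}$ with $\xi=x_{j-1}(\Delta)\ge\rho_j$. Apply (I) to its
probe in (ii), whose first coordinate may be taken to be at most $t$. By
(\ref{scan}) and $D_j\ge E_{j-1}$, the value of $\mu_j$ there is at most
$\xi-a_j-E_{j-1}-\eta+o(\lambda)$, where
\[ \eta=\min\{D_j/2,\ \xi-\rho_j-E_j\}. \]
By (\ref{step}), $f$ is then carried at level $j$ with type
\begin{equation}\label{gain}
\big(x_j(\Delta)+\eta/2-o(\lambda),\ y_j(\Delta)+\eta-o(\lambda)\big).
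\end{equation}
Since $\eta\ge-E_j$, this proves (ii) for $\Delta\ge a_{j-1}$.
Claim~\ref{sched}(c) covers the smaller $\Delta$.

If $t'>\rho_j+\gamma D_j$, then (II) at $t'$ gives (i). Otherwise
$E_j=\gamma D_j$. In that case use (\ref{gain}) with
$\Delta=\Delta_j-\Gamma$, where $\Gamma=o(\lambda)$ is of larger order than
$d$ and than the error in (\ref{gain}). By Claim~\ref{sched}(a) we have
$\xi-\rho_j\ge\lambda/3-\Gamma$, and so $\eta\ge2\gamma D_j$. By
Claim~\ref{sched}(b) the second coordinate is at least $\Gamma/4$. Again (i)
holds.

Now let $j=p$. As $a_p=0$ and $\mu_p\ge0$, inequality (\ref{scan}) gives
$t'\ge D_p-o(\lambda)$. On the other hand $t'<\kappa+2d$, since otherwise
(II) would produce the discarded type $(\kappa,\kappa)$. Hence
$D_p=o(\lambda)$. From $D_{j+1}\ge E_j\ge\gamma D_j$ we conclude that every
$D_j$ is $o(\lambda)$. Its nonnegative summands $E_{j-1}$ and
$\lambda-\mu_j(t)$ are then both $o(\lambda)$.
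\end{proof}

\begin{claim}\label{confined}
For $1\le j<p$, level $j$ is confined to size $2^{\rho_j+o(\lambda)}$.
\end{claim}
\begin{proof}
By Claim~\ref{rigid} there are an integer $R=2^{\rho_j+o(\lambda)}$ and a
number $Q=2^{o(\lambda)}$, with $Q\to\infty$, for which the following holds
whp. In every pass $i>j$, at least $L/Q$ keys of the block of $f$ have rank
within $3R$ of the rank of $f$. Call such a key {\em dense}.

Split the ranks into bins of length $R$. We build lists out of bins, from
level $p$ down to level $j$. At level $p$ one bin per wire suffices. Suppose
that at level $i>j$ we have lists of at most $H$ bins, with $f$ listed whp.
Call a bin {\em popular} in a block if it is on the lists of at least $L/Q^2$
outputs. A block has at most $HQ^2$ popular bins.

In a block with $l$ outputs, at most $7Ql/L$ bins contain dense keys. An
unpopular bin contains fewer than $L/Q^2$ listed keys of the block. So at
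most $7l/Q$ of its keys are dense, listed, and in an unpopular bin. Give each
wire of level $i-1$ the popular bins of the blocks of which it is an input.
These lists have at most $3HQ^2$ bins, and $f$ is listed whp. We finish with
at most $(3Q^2)^p=2^{o(\lambda)}$ bins.
\end{proof}

\head{The contradiction.}
We now run through the passes again, this time without losing the surplus
$\omega$. Let $\mathcal D=\{a_i,\Delta_i:0\le i<p\}$. We show that for each
$j<p$ there is a surplus $\omega_j\to\infty$, with $\omega_j\le\omega$, such
that the following holds. For each $\Delta\in\mathcal D$ with
$\Delta\le\Delta_j$, some probe of level $j$ and type
$(x_j(\Delta)+\omega_j,\,y_j(\Delta)+\omega_j)$ carries $f$ whp. For $j=0$
take $\omega_0=\omega/2$.

Let $1\le j<p$ and write $\omega'=\omega_{j-1}$. By Claim~\ref{sched}(c) it
suffices to treat $\Delta\ge a_{j-1}$, so that
$\xi=x_{j-1}(\Delta)\ge a_{j-1}\ge\rho_j$. We assert that whp
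\begin{equation}\label{sharp}
\mu_j(\xi+\omega')\le\xi-a_j+\omega'/2 .
\end{equation}
To prove this, use the probe of level $j-1$ that belongs to $\Delta_{j-1}$.
Its type is $(x,y)$ with $x=\rho_{j-1}+\omega'$ and $y\ge\omega'$.

If $\xi>\rho_j$, the difference is a fixed positive multiple of $\lambda$.
Then (\ref{sharp}) follows from Claims~\ref{confined} and~\ref{crowd}, with
$z=\xi+\omega'$ and $K=2^{\omega'/2}$.

If $\xi=\rho_j$, then Claim~\ref{sched}(a) forces $\rho_j=a_j+\lambda/2$. By
(\ref{step}), $\Delta_j=\Delta_{j-1}$ and $y\ge\lambda+\omega'$. Apply
Claim~\ref{transfer} with
\[ m=\lambda,\quad s=\lambda/2,\quad z=x-\lambda/2=\xi+\omega',\quad
m'=(\lambda+\omega')/2 . \]
The new probe has type $(\rho_j+\lambda/4,\lambda/2)$. Outside an event of
probability $o(1)$, it carries $f$ whenever (\ref{sharp}) fails. But by
Claims~\ref{confined} and~\ref{lists}, with $\sigma=\lambda$, it carries $f$
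with probability only $o(1)$. So (\ref{sharp}) holds in this case too.

Now apply Claim~\ref{transfer}(a) to the probe for $\Delta$, with $m$ equal
to the right side of (\ref{sharp}). By (\ref{step}), this completes the
induction with $\omega_j=\omega'/2-C$.

Since $\rho_{p-1}=\lambda$, we have reached a probe of level $p-1$ and type
$(\lambda+\omega_{p-1},\omega_{p-1})$ that carries $f$ whp. A short key on a
given wire of level $p-1$ can end in only $2L+1$ positions. So this level is
confined to size $2L+1$. By Claim~\ref{lists} with $\sigma=\omega_{p-1}$, the
probe carries $f$ with probability $o(1)$. This contradiction proves $(*)$
and the theorem.
\hspace*{\fill}$\Box$

\begin{theorem}\label{average}
For fixed $p$, every $p$-pass scheme makes $\Omega(n^{1+\alpha_p})$
inversions and comparisons on average over the $n!$ inputs. In particular,
this holds for $p$-pass Shellsort with any increments. The implied constant
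depends only on $p$.
\end{theorem}
\begin{proof}
By Theorem~\ref{sets} with $b=1$, more than half of the inputs cost at least
$cn^{1+\alpha_p}$.
\end{proof}

We list some consequences.
\begin{enumerate}
\item For $p=2$ the bound is $\Omega(n^{5/3})$, which ordinary Shellsort
attains \cite{Kn73}. No other choice of chains improves on its order.
\item For $p=3$ the bound is $\Omega(n^{3/2})$, in place of
$\Omega(n^{4/3})$ in \cite{JLV00}. This is the order that Janson and Knuth
conjectured to be attainable.
\item For $p=4$ and $p=5$ the bounds are $\Omega(n^{25/18})$ and
$\Omega(n^{57/43})$, in place of $\Omega(n^{5/4})$ and $\Omega(n^{6/5})$.
\item There are at most $n^p$ increment sequences, so we may take
$b=1+p\log n$ and a union bound. Thus Shellsort needs
$\Omega(n(n/\log n)^{\alpha_p})$ inversions on average even if the best
increments are chosen separately for each input.
\item Start from any input and shuffle the keys only within groups of $m$
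consecutive ranks. By restriction, the average cost is still
$\Omega(nm^{\alpha_p})$ for large $m\le n$.
\end{enumerate}

\section{The Upper Bound}
The same schedule yields an optimal scheme. The idea is to keep the binary
digits of a position ordered by their influence on the key stored there.

\begin{theorem}\label{upper}
For all $n$ and $p$ there is a $p$-pass scheme with average cost
$O(pn^{1+\alpha_p})$, where the implied constant is absolute. Hence, for fixed
$p$, the least average cost of a $p$-pass scheme is
$\Theta(n^{1+\alpha_p})$.
\end{theorem}
\begin{proof}
We give a random scheme with this expected cost on every input. Averaging
then yields a fixed scheme. By padding with large keys and restricting, we
may assume $n=2^N\ge4$. Put $\lambda=\alpha_pN$. We may also assume
$\lambda\ge2$. Otherwise use the largest number of passes for which
$\lambda\ge2$; then $\lambda=O(1)$ and the cost is $O(pn)$.

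Number positions and ranks from $0$, and write $\oplus$ for bitwise addition.
In pass $j$ put $h=2^{\lceil a_j\rceil}$. The lowest $\lceil a_j\rceil$ bits
of a position give its column, and the others give its row. The pass has
three steps:
\begin{enumerate}
\item In each row, add to the column numbers, with $\oplus$, an independent
uniform element of $\{0,\ldots,h-1\}$.
\item Insertion-sort the columns.
\item If $j<p$, permute the bits of the positions as specified below.
\end{enumerate}
Steps 1 and 3 only rename positions. Pass $p$ has a single column, so this is
a scheme.

Fix a threshold $t$. Let $A$ be the current set of positions of the $t$
smallest keys. The {\em influence} of a set $H$ of bits is the maximum of
$\E|A\triangle(A\oplus g)|$ over all $g$ supported on $H$. Influence is
monotone and subadditive in $H$. Put $s_j(x)=G_j(x)-x$ for $0\le x<\rho_j$,
and $s_j(x)=\min\{x,N\}$ for $x\ge\rho_j$. For $j<p$ we maintain:
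\begin{equation}\label{inv}
\mbox{after pass $j$, the lowest $\lceil s_j(x)\rceil$ bits have influence
at most $8\cdot2^x$.}
\end{equation}
This is trivial for $j=0$, and also for $x<a_j$, where $s_j(x)=0$.

Let $1\le j<p$, and condition on the set $A$ before pass $j$. Let $n_c$ be
the number of its elements in column $c$ after step 1. For $g<h$, the
difference $n_c-n_{c\oplus g}$ is a sum of independent variables of mean
zero, one for each row. Their total variance is $|A\triangle(A\oplus g)|/h$.
The set $A'$ after step 2 therefore satisfies
\begin{equation}\label{root}
\E|A'\triangle(A'\oplus g)|=\sum_c\E|n_c-n_{c\oplus g}|
\le\sqrt{h\,|A\triangle(A\oplus g)|}.
\end{equation}

For $x\ge a_j$ put $\bar x=\min\{x,\rho_j\}$. Let $H(x)$ consist of the lowest
$\lceil\min\{a_j,s_{j-1}(2\bar x-a_j)\}\rceil$ column bits and the lowest
$\lceil x-a_j\rceil$ row bits (all of them, if there are fewer). By
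(\ref{inv}), (\ref{root}) and Jensen's inequality, these column bits have
influence at most $(8h2^{2\bar x-a_j})^{1/2}\le4\cdot2^x$ after step 2. The
columns are sorted, so the row bits have influence at most
$h2^{\lceil x-a_j\rceil}\le4\cdot2^x$. Thus $H(x)$ has influence at most
$8\cdot2^x$.

The sets $H(x)$ increase with $x$. We check that $|H(x)|\ge s_j(x)$.

For $x<\rho_j$ we have $2x-a_j<\rho_{j-1}$, and so
$s_{j-1}(2x-a_j)=G_j(x)-2x+a_j$. This is at most $a_j$, because $G_j$ is
convex, $G_j(0)=0$ and $G_j(\rho_j)\le2\rho_j$. There are enough row bits
since $\rho_j\le N-1$. Hence $|H(x)|\ge G_j(x)-x$.

For $x\ge\rho_j$ it suffices that $H(x)$ contains all column bits. If
$2\rho_j-a_j=\rho_{j-1}$, then $s_{j-1}(2\rho_j-a_j)=\rho_{j-1}>a_j$.
Otherwise $\Delta_j<\Delta_{j-1}\le N$. Then $\Delta_j=2\rho_j$, and
$s_{j-1}(2\rho_j-a_j)=a_j$.

In step 3, reorder the bits of $H(\rho_j)$ so that every $H(x)$ becomes an
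initial segment. This restores (\ref{inv}). It involves only the lowest
$|H(\rho_j)|\le\rho_j+2$ bits.

It remains to bound the cost. The mean of $n_{c\oplus g}$ over $g<h$ is
$t/h$, and the column bits have influence at most $4\cdot2^{\rho_j}$. Hence
\[ \E|A'\triangle[0,t)|\le\sum_c\E|n_c-t/h|+h=O(2^{\rho_j}). \]
Step 3 adds $O(2^{\rho_j})$ to this quantity. Its sum over $t$ is the total
distance of the keys from their ranks. So the expected total distance is
$O(n2^{\rho_j})$ both before and after step 3. It is at most $n2^{\rho_0}$ at
the start and zero at the end.

Step 1 moves each key less than $h$. In step 2 of pass $j$ the keys therefore
move, in expectation, $O(n2^{\rho_{j-1}}/h)=O(n2^\lambda)$ rows in all. The
number of inversions of a permutation is at most the sum of its displacements
\cite{DG77}. So each pass has expected cost
$O(n2^\lambda)=O(n^{1+\alpha_p})$.
\end{proof}

\section{Conclusion}
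For a fixed number of passes, the average cost of oblivious insertion sorting
is determined up to a constant factor. The lower bound applies to Shellsort
without any assumption on its increments. The following questions are not
answered here.
\begin{enumerate}
\item Is $\Omega(pn^{1+\alpha_p})$ a lower bound for all $p\le\log n$, with an
absolute constant? Theorem~\ref{upper} would then be tight in this whole
range. Our proof gives no explicit dependence of the constant on $p$.
\item Is ordinary Shellsort within a constant factor of the best scheme for
every fixed $p$, as it is for $p\le2$?
\item What is the right dependence on $b$ in Theorem~\ref{sets}?
\end{enumerate}

\end{document}
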